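\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\expE}{\mathbb{E}}
\newcommand{\Rm}{\mathbb{R}}
\newcommand{\Zm}{\mathbb{Z}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Hm}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nres}{\nu^{\rm res}}
\newcommand{\nabs}{\nu^{\rm abs}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Cauchy approximation for the net flux through a sign-changing random conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
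We study the net flux through a lattice torus of dimension $d\ge2$ whose edges carry independent random conductances. For positive conductances the flux converges to a constant and has Gaussian fluctuations. We determine its limit law when the conductances take both signs, so that the equation is not elliptic. For every compactly supported density of bounded variation that charges both half-lines, the flux does not concentrate: the ratio of its density to a non-degenerate Cauchy density tends to one, uniformly on the real line. The complex parameter of the Cauchy law is the limit of the homogenized conductivity as a small dissipation is removed. We prove that this limit exists and has positive imaginary part at every point inside the resonance band, and that the Bergman--Milton spectral measure has a continuous positive density there. The proof is a Lindeberg-type argument in which rare isolated resonances are exchanged for absorbing edges.
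\end{abstract}

\section{Introduction}

Let $D_L=(\Zm/L\Zm)^d$, and let $E_L$ be its set of edges $x=(k,k+e_j)$. We are concerned with the equation
\be\label{corr}
\nabla^*\big(a\,(\nabla\phi+e_1)\big)=0\quad\text{on }D_L ,
\ee
where the conductances $a=(a_x)_{x\in E_L}$ are random and may have either sign. Here $\nabla\phi(x)=\phi(k+e_j)-\phi(k)$, $\nabla^*$ is the transpose of $\nabla$, and $e_1$ also denotes the field equal to $1$ on edges parallel to $e_1$ and to $0$ on the others. The quantity of interest is the net flux
\be\label{flux}
\Gamma_L=\Gamma_L(a)=L^{-d}\,\ip{e_1}{a(\nabla\phi+e_1)},\qquad \ip{u}{v}=\sum_{x\in E_L}u_xv_x .
\ee
When $a$ is uniformly positive, $\Gamma_L$ converges to the homogenized conductivity and its fluctuations are asymptotically normal. Nolen \cite{N} proved a quantitative form of this central limit theorem in the continuum, and the lattice case is treated in \cite{GN,Ross}.

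Conductances of both signs describe a network of capacitors and inductors driven at a fixed frequency, which is the standard lattice model of a metal--dielectric composite \cite{CGLL}. Dykhne \cite{Dyk} showed that a symmetric planar mixture of two conductivities has their geometric mean as its effective conductivity. If the two have opposite signs, the formula gives an imaginary number. An infinite network of lossless elements would then absorb energy, although $\Gamma_L$ is real for every finite $L$. This is known as the absorption paradox \cite{DSZ,Fy}. We show that such absorption occurs in every dimension $d\ge2$, with no symmetry between the two signs, and we identify what the complex number means for a finite sample: it is the parameter of the limiting Cauchy law of $\Gamma_L$.

\subsection*{The random coefficient $a$}

The $a_x$ are independent with a common density $\rho$. We assume throughout that
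\be\label{BV}
\rho\ \text{ has compact support and bounded variation.}
\ee
Let $a_*<a^*$ be the smallest and largest points of the support. We say that $a$ \emph{changes sign} if $a_*<0<a^*$. Examples are the uniform law on $[-1,2]$, and the uniform law on $[-1-\delta,-1]\cup[1,1+\delta]$, which models components with an arbitrarily small tolerance $\delta$. The determinant of (\ref{corr}) on functions of mean zero is a nonzero polynomial in $a$, so $\Gamma_L$ is well defined almost surely.

\subsection*{The effective conductivity}

Let $\Hm$ be the open upper half-plane, and let $\Pi$ be the orthogonal projection onto gradient fields. Adding $z\in\Cm\setminus[-a^*,-a_*]$ to every conductance gives
\[
\Gamma_L(a+z)=z+L^{-d}\ip{e_1}{ae_1}-L^{-d}\ip{\Pi ae_1}{(\Pi a\Pi+z)^{-1}\Pi ae_1}.
\]
For real $z>-a_*$ the problem is uniformly elliptic. It is then known that the effective conductivity matrix of the torus, whose $(1,1)$ entry is $\Gamma_L(a+z)$, converges in probability to a deterministic multiple $\bar\Gamma(z)$ of the identity \cite{CI}. These functions of $z$ are holomorphic and locally uniformly bounded, so Vitali's theorem extends the convergence to all $z\notin[-a^*,-a_*]$:
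\be\label{hom}
\expE\,|\Gamma_L(a+z)-\bar\Gamma(z)|\to0,\qquad
\bar\Gamma(z)=z+\expE[a_x]-\int\frac{\mu(d\lambda)}{\lambda+z}.
\ee
The finite positive measure $\mu$ on $[a_*,a^*]$ is the analogue for this model of the spectral measure of Bergman, Milton, and Golden and Papanicolaou \cite{Ber,Mil,GP}. We call $[-a^*,-a_*]$ the resonance band, and we call the imaginary part of a conductance its \emph{loss}.

\subsection*{Main results}

For a constant $c>0$ depending on $d$ and $\rho$, we write
\be\label{omega}
\omega(\eta)=\exp\big(-c\,|\log\eta|^{1/(2d)}\big).
\ee
If $\rho$ is bounded below near $0$, we may take $\omega(\eta)=\eta^c$ instead.

\begin{theo}\label{theo:main}
Let $d\ge2$, and suppose that $a$ changes sign. Then $\bar\Gamma=\lim_{\eta\downarrow0}\bar\Gamma(i\eta)$ exists and $\im\bar\Gamma>0$. Let
\[
p(t)=\frac1\pi\,\frac{\im\bar\Gamma}{|t-\bar\Gamma|^2}
\]
be the Cauchy density with parameter $\bar\Gamma$. There are constants $C,L_0,\eta_0>0$ such that, for $L\ge L_0$, the random variable $\Gamma_L$ has a density $p_L$, and
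\be\label{mainbound}
\Big\lVert\frac{p_L}{p}-1\Big\rVert_{L^\infty(\Rm)}\le C\,\omega(\eta)+C\eta^{-2}\,\expE\,|\Gamma_L(a+i\eta)-\bar\Gamma(i\eta)|
\ee
for all $\eta\in(0,\eta_0]$. In particular, $p_L/p\to1$ uniformly on $\Rm$ as $L\to\infty$.
\end{theo}

Thus $\Gamma_L$ converges in total variation to a Cauchy law, without centering or scaling, however small the proportion of negative edges. The next theorem has no sign assumption, so it also applies to uniformly elliptic laws.

\begin{theo}\label{theo:lap}
Let $d\ge2$. The function $\bar\Gamma(z)$ extends continuously from $\Hm$ to $\Hm\cup(-a^*,-a_*)$, and the extension has strictly positive imaginary part. On the whole interval $(a_*,a^*)$, including any gaps in the support of $\rho$, the measure $\mu$ has the continuous, strictly positive density $\pi^{-1}\im\bar\Gamma(-\lambda)$.
\end{theo}

The same number $\bar\Gamma$ is the homogenized coefficient for ensemble averages of solutions. For a smooth real vector field $h$ on $\Rm^d/\Zm^d$, let $h_L(k,k+e_j)=h_j(k/L)$.

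\begin{cor}\label{cor}
Let $d\ge2$, and suppose that $a$ changes sign.

(i) Let $u_{L,\eta}$ solve $\nabla^*((a+i\eta)\nabla u_{L,\eta})=\nabla^*h_L$ on $D_L$, and let $\bar u$ solve $\nabla\cdot(\bar\Gamma\nabla\bar u)=\nabla\cdot h$ on $\Rm^d/\Zm^d$. Then for every smooth $h'$,
\[
L^{-d}\,\expE\ip{h'_L}{\nabla u_{L,\eta}}\to\int h'\cdot\nabla\bar u
\]
as $L\to\infty$ and $\eta\downarrow0$, with no relation required between $L$ and $\eta$.

(ii) If $d=2$ and $-1/a_x$ has the same law as $a_x$, then $\bar\Gamma=i$, and $\Gamma_L$ converges to the standard Cauchy law.
\end{cor}

Part (ii) applies, for instance, to $\rho(s)=(4|s|\log\kappa)^{-1}$ on $1/\kappa\le|s|\le\kappa$, for any $\kappa>1$. The restriction $d\ge2$ in Theorem \ref{theo:main} is necessary. For $d=1$, $\Gamma_L$ is a harmonic mean, and it converges to a constant if $\rho$ vanishes near $0$ and $\expE[1/a_x]\ne0$. Our proof uses the density $\rho$ in an essential way. It does not cover two-point laws or continuum media, and we do not try to turn (\ref{mainbound}) into an explicit rate in $L$.

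To our knowledge, no limit theorem was available for the flux through an i.i.d.\ network in dimension $d\ge2$ inside the resonance band. The Gaussian fluctuation theory \cite{BSW,DGO,GN,N,Ross} and the recent high-contrast theory \cite{AK,AKL} require coefficients with a sign. Homogenization with sign-changing coefficients has been proved for periodic media under T-coercivity or large-contrast conditions \cite{BDT,BR,DGJ}, and for laminates \cite{Wau}. The representation (\ref{hom}) gives boundary values of $\bar\Gamma(z)$ only almost everywhere, and says nothing about their being non-real. Jonckheere and Luck \cite{JL} computed the spectral density of binary networks numerically and discussed heuristic arguments that it fills the band. Fyodorov \cite{Fy} studied the resonances of a mean-field network.

The closest results on Cauchy limits come from spectral theory. Aizenman and Warzel \cite{AW} showed that a Herglotz function with singular spectrum has a Cauchy distribution when its argument is shifted at random over a long interval. Exact Cauchy laws also occur when the disorder itself is Cauchy distributed \cite{Bro,Llo}. In Theorem \ref{theo:main} the frequency is fixed, the disorder is bounded, and the limit is shown to be non-degenerate.

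The idea of the proof is as follows. A network with absorbing edges is insensitive to small changes of its law, because the total absorbed power is bounded. A lossless network has no such edges. It does contain rare blocks that support a well localized mode, and we show that, on average, the central edge of such a block acts as an absorber. Replacing it by a complex conductance creates an error much smaller than the power that the new edge absorbs. These errors can therefore be summed over the torus, uniformly in $L$.

Several ingredients are classical. The replacement follows Lindeberg's method (see \cite{Chat}), and the complex conductance is the one prescribed by the coherent potential approximation \cite{Sov}. Contour deformation in the disorder variables is used in \cite{CFS}, and rare local configurations are used in \cite{HM,Weg} to bound the density of states from below. Our localized modes are embedded eigenfunctions in the tradition of von Neumann and Wigner.

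Section \ref{sec:cauchy} sets up the replacement method and states the main estimate, Theorem \ref{theo:key}. Section \ref{sec:determ} collects deterministic bounds. The main estimate and the results above are proved in Section \ref{sec:main}, except for the existence of localized modes, which is established in Section \ref{sec:res}.

The bracket $\ip{\cdot}{\cdot}$ is bilinear, also for complex fields. We write $\norm{v}_B^2=\sum_{x\in B}|v_x|^2$ and $\norm{v}=\norm{v}_{E_L}$. The letters $C$ and $c$ stand for positive constants that depend only on $d$ and $\rho$.

\section{Cauchy approximation}\label{sec:cauchy}

A real random variable $X$ is Cauchy with parameter $\sigma\in\Hm$ exactly when $\expE(X+w)^{-1}=(\sigma+w)^{-1}$ for all $w\in\Hm$. We will use this relation to define $\sigma$, and then show that $\sigma$ is nearly constant. A slightly more general setting will also give Corollary \ref{cor}.

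A field on $E_L$ is \emph{curl-free} if its circulation around every unit square vanishes. Fix a triple $(V,f,w)$ of the following kind:
\begin{itemize}
\item $V$ is the complex span of a space of real curl-free fields that contains all gradients;
\item $f\in V$ is real and $\norm f=1$;
\item $\im w\ge0$, and either $w=0$ or $f$ is orthogonal to all gradients.
\end{itemize}
For complex conductances $A\in\Hm^{E_L}$ define
\[
\cE_A(u,v)=\ip{u}{Av}+w\ip fu\ip fv .
\]
Since $\im\cE_A(v,\bar v)>0$ for $v\ne0$, there is a unique $F=F(A)\in V$ with
\be\label{Feq}
\cE_A(F,v)=\ip fv\quad\text{for all }v\in V .
\ee
Let $g=\ip fF$. For $B\subset E_L$, let $W_B=\sum_{x\in B}\im A_x\,|F_x|^2$ be the power absorbed in $B$. Taking $v=\bar F$ gives the power balance
\be\label{power}
W_{E_L}=-\im g-\im w\,|g|^2 .
\ee
In particular $\im g<0$. Set $\Gamma=1/g-w$. Then $v=F/g$ satisfies
\be\label{Gam}
\ip fv=1,\qquad \ip{Av}{v'}=\Gamma\ip f{v'}\quad\text{for all }v'\in V,
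\ee
so $\Gamma$ does not depend on $w$. If $V$ is spanned by the gradients and $e_1$, and $f=L^{-d/2}e_1$, then $\Gamma=\Gamma_L(A)$.

Now let $A$ be random, with values in a compact subset of $\Hm^{E_L}$. Define $\sigma$ by
\[
\frac1{\sigma+w}=\expE g=\expE\frac1{\Gamma+w}.
\]
By (\ref{power}) and the inequality $\expE|g|^2\ge|\expE g|^2$,
\be\label{meanpower}
0<\expE W_{E_L}\le|\expE g|^2\,\im\sigma .
\ee
Hence $\sigma\in\Hm$. Let $d_\Hm$ be the hyperbolic distance on $\Hm$, with length element $|dz|/\im z$. If $\nu$ is a measure on $\Hm^B$, we write $\nu(\cdot)$ for integration over the conductances in $B$, with the others held fixed.

\begin{lem}\label{lem:interp}
Let $B_1,\dots,B_m$ be disjoint sets of edges. Suppose that the restrictions of $A$ to these sets and to their complement are independent, and that the restriction to $B_j$ has law $\nu_j$. Let $\tilde\nu_j$ be compactly supported probability measures on $\Hm^{B_j}$, and let $\delta>0$ and $M\ge2$. Suppose that, for every $j$ and every choice of conductances in $\Hm$ outside $B_j$,
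\be\label{local}
|\tilde\nu_j(g)-\nu_j(g)|\le\delta\,\tilde\nu_j(W_{B_j}),\qquad \tilde\nu_j(W_{B_j})\le M\,\nu_j(W_{B_j}).
\ee
Then replacing every $\nu_j$ by $\tilde\nu_j$ moves $\sigma$ by at most $2\delta\log M$ in the distance $d_\Hm$.
\end{lem}

\noindent{\bf Proof:} Let $\expE_s$ and $\sigma_s$ correspond to the block laws $(1-s)\nu_j+s\tilde\nu_j$, and put $Q_s=\sum_j\expE_s[\tilde\nu_j(W_{B_j})]$. By (\ref{local}),
\[
\Big|\frac d{ds}\expE_sg\Big|=\Big|\sum_j\expE_s[\tilde\nu_j(g)-\nu_j(g)]\Big|\le\delta Q_s,\qquad
\expE_sW_{E_L}\ge\Big(s+\frac{1-s}M\Big)Q_s .
\]
Since $|\sigma_s'|=|\expE_sg|^{-2}|\frac d{ds}\expE_sg|$, it follows from (\ref{meanpower}) that
\[
\frac{|\sigma_s'|}{\im\sigma_s}\le\frac{\delta}{s+(1-s)/M}.
\]
The integral of the right side over $[0,1]$ is at most $2\delta\log M$.\qed

This bound depends neither on the number of blocks nor on $w$. It will lead to the following estimate, in which $\sigma_L(\eta)$ denotes the value of $\sigma$ for $A=a+i\eta$.

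\begin{theo}\label{theo:key}
Let $d\ge2$, and suppose that $a$ changes sign. There are constants $C,L_0,\eta_0>0$ and a compact set $K\subset\Hm$ such that
\[
\sigma_L(\eta)\in K,\qquad|\sigma_L(\eta)-\sigma_L(\eta')|\le C\,\omega(\eta)
\]
for all $L\ge L_0$, all $0<\eta'\le\eta\le\eta_0$, and all triples $(V,f,w)$.
\end{theo}

\section{Deterministic estimates for solutions of the network equation}\label{sec:determ}

The bounds in this section involve no assumption on the law of the conductances, and they are uniform in the triple $(V,f,w)$.

\subsection*{Dependence on one edge}

We begin with the usual rank-one formulas.

\begin{lem}\label{lem:rank}
Fix an edge $x$. There are $\chi,F^0\in V$ and $\Sigma\in\Cm$, holomorphic in $A\in\Hm^{E_L}$ and independent of $A_x$, such that $\chi_x=1$, $F^0_x=0$, and
\be\label{chi}
\cE_A(\chi,v)=(A_x+\Sigma)\,v_x\quad\text{for all }v\in V,\qquad \im\Sigma\ge\sum_{y\ne x}\im A_y\,|\chi_y|^2 .
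\ee
With $\tau=\ip f\chi$,
\be\label{rank}
F=F^0+\frac{\tau}{A_x+\Sigma}\,\chi,\qquad g=\ip f{F^0}+\frac{\tau^2}{A_x+\Sigma},\qquad\frac{\partial g}{\partial A_x}=-F_x^2 .
\ee
\end{lem}

\noindent{\bf Proof:} Let $V_x=\{v\in V:v_x=0\}$. Define $\chi$ by $\chi_x=1$ and $\cE_A(\chi,v)=0$ for $v\in V_x$. Let $F^0\in V_x$ solve (\ref{Feq}) for $v\in V_x$. Both problems are uniquely solvable and neither involves $A_x$. Put $\Sigma=\cE_A(\chi,\chi)-A_x$. The identity in (\ref{chi}) holds because $v-v_x\chi\in V_x$, and the choice $v=\bar\chi$ gives the inequality. The formula for $F$ is checked by testing against $V_x$ and against $\chi$. The other two formulas follow from it.\qed

The next lemma is an inequality of Remez type. It bounds the field on one edge, for any lossy configuration of a block, by its average over a small set of configurations.

\begin{lem}\label{lem:remez}
Let $x\in B$ and $n=|B|$. Let $A,A'\in\Hm^{E_L}$ agree outside $B$. Suppose that on $B$ we have $|A|\le R_0$, $|A'|\le R$ and $\im A'\ge\theta$, where $\theta\le1\le R$. Let $0<\epsilon\le1$. Let $\xi_y$, $y\in B\setminus\{x\}$, be independent and uniform on $[-\epsilon,\epsilon]$, and let $\xi_y=0$ for all other $y$. Then, with $C$ depending only on $R_0$,
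\[
|F_x(A')|^2\le\Big(\frac{CR^2}{\epsilon\theta}\Big)^{2n}\,\expE_\xi|F_x(A+\xi)|^2 .
\]
\end{lem}

\noindent{\bf Proof:} We change one coordinate at a time. By Lemma \ref{lem:rank} applied to the edge $y$, as a function of the conductance $s$ on $y$ we have $F_x=l(s)/(s+\Sigma)$, with $l$ affine and $\im\Sigma\ge0$. For $s$ in the segment $A_y+[-\epsilon,\epsilon]$,
\[
|s+\Sigma|\le|A_y'+\Sigma|+CR\le(CR/\theta)\,|A'_y+\Sigma| .
\]
Also, $|l(A'_y)|^2$ is at most $(CR/\epsilon)^2$ times the average of $|l|^2$ over this segment. So each $y\ne x$ costs a factor $(CR^2/\epsilon\theta)^2$. For $y=x$ the function $l$ is constant, and no average is needed.\qed

\subsection*{Dependence on a block}

For $x=(k,k+e_j)$ and $2\le\ell\le L/2-1$, let $B_\ell(x)$ be the set of edges with both endpoints in $k+[-\ell,\ell]^d$. Given a set $B$ and the conductances outside it, let $A^B$ be the configuration obtained by setting all conductances in $B$ equal to $i$, and define
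\be\label{P}
P=\norm{F(A^B)}_B^2 .
\ee

\begin{lem}\label{lem:block}
Suppose that $|A|\le R_0$ on $B$, and let $t_1\le t_2\le t_3$ be the three smallest values of $\im A_y$, $y\in B$, counted with multiplicity. Then, with constants depending only on $R_0$,
\be\label{compare}
cP\le\norm{F(A)}_B^2\le Ct_1^{-2}P .
\ee
If $B=B_\ell(x)$, or if $B=E_L$ and $L\ge3$, then also
\be\label{t23}
|F_x(A)|^2\le\frac{CP}{t_2t_3}.
\ee
\end{lem}

\noindent{\bf Proof:} Let $A$ and $A'$ agree outside $B$, and let $D=F(A)-F(A')$. Then $\cE_A(D,v)=\ip{(A'-A)F(A')}{v}$ for $v\in V$. Taking $v=\bar D$ gives
\be\label{energy}
Q:=\sum_{y\in B}\im A_y\,|D_y|^2\le\norm{A-A'}_\infty\norm{F(A')}_B\norm{D}_B .
\ee
With $A'=A^B$ this gives the upper bound in (\ref{compare}). Exchanging the roles of $A$ and $A^B$ gives the lower bound.

For (\ref{t23}) take $A'=A^B$ and use that $D$ is curl-free. The edge with the smallest loss lies on a unit square contained in $B$, so the value of $D$ there is a signed sum of three other values. Hence $t_2\norm D_B^2\le4Q$, and (\ref{energy}) gives $Q\le CP/t_2$.

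The edge $x$ lies on two unit squares in $B$ that have no other edge in common. So $D_x$ can be computed from any one of three disjoint sets: $\{x\}$, or the other three edges of either square. One of these sets avoids the two edges with the smallest losses. Therefore $|D_x|^2\le3Q/t_3$, and (\ref{t23}) follows.\qed

\section{Application to the random network}\label{sec:main}

Suppose that $d\ge2$ and that $a$ changes sign. A function of bounded variation is continuous outside a countable set. Hence there are $c_0,r>0$ and $b_-<0<b_+$, with $2r<|b_\pm|$, such that
\be\label{lower}
\rho\ge c_0\quad\text{on }[b_\pm-2r,\,b_\pm+2r].
\ee
We call $b\in\Rm$ \emph{admissible} if $\rho\ge c_0$ on $[b-r,b+r]$. When $\rho$ is bounded below near $0$, we choose $c_0$ and $r$ so that $0$ is admissible. The constants in the proof of Theorem \ref{theo:key} depend on $\rho$ only through $c_0$, $r$, $b_\pm$, and upper bounds for $|a_*|$, $|a^*|$ and the variation of $\rho$.

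An \emph{$\epsilon$-resonator} in $B=B_\ell(x)$ consists of admissible numbers $(b_y)_{y\in B}$ and a real gradient field $\psi$, vanishing outside $B$, such that
\be\label{res}
\psi_x=1,\qquad\norm\psi\le C,\qquad|\ip\psi{bv}|\le\epsilon\norm v_B\quad\text{for all curl-free }v .
\ee
The following lemma is proved in Section \ref{sec:res}.

\begin{lem}\label{lem:res}
There is $c_1>0$ such that, for all sufficiently large $\ell$, every block $B_\ell(x)$ has an $e^{-c_1\ell}$-resonator. If $0$ is admissible, every block $B_2(x)$ has an $\epsilon$-resonator for every $\epsilon>0$.
\end{lem}

\subsection*{Replacing a resonator by an absorber}

Fix $B=B_\ell(x)$, an $\epsilon$-resonator $(b,\psi)$ in $B$, and arbitrary conductances in $\Hm$ outside $B$. Let $n=|B|$. For $\eta\in(0,1/2)$ put $\Lambda=n\log(1/\eta)$, and assume that
\be\label{param}
\epsilon\Lambda\le1/C_1,\qquad\log(1/\eta)\ge C_1\,n\,\big(n+\log(1/\epsilon)\big),
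\ee
where $C_1$ is a sufficiently large constant. In particular $\eta\le\epsilon\le1/n$. Fix also losses $\eta_y\in[\eta/2,\eta]$ for $y\in B$.

We define two probability measures $\nres$ and $\nabs$ on $\Hm^B$. Let
\[
\gamma(z)=\frac{e^{-z^2/\epsilon^2}}{\epsilon\sqrt\pi},\qquad T=4\sqrt\Lambda .
\]
Let $t$ have the density $\gamma$ conditioned on $|t|\le T\epsilon$, and let $\xi$ be as in Lemma \ref{lem:remez} and independent of $t$. Under both measures,
\be\label{config}
A_y=b_y+\xi_y+t+i\eta_y,\qquad y\in B\setminus\{x\}.
\ee
Under $\nres$ we set $A_x=b_x+X+i\eta_x$, where $X$ is independent of $(t,\xi)$ and has the semicircle law on $[-r,r]$. Under $\nabs$ we set $A_x=b_x+ir/2+i\eta_x$. By (\ref{param}) we have $(T+1)\epsilon\le r$. Let
\[
\Theta=\nabs(|F_x|^2).
\]
Apply Lemma \ref{lem:remez} for each $t$ and then average over $t$. If $|A|\le R$ and $\im A\ge\theta$ on $B$, with $\theta\le1\le R$, we obtain
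\be\label{remez2}
|F_x(A)|^2\le\Big(\frac{CR^2}{\epsilon\theta}\Big)^{2n}\Theta .
\ee

\begin{lem}\label{lem:swap}
Under these assumptions, $|\nres(g)-\nabs(g)|\le C\epsilon\Lambda^2\,\Theta$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:swap}:} For $u\in\Hm$ let
\[
m(u)=\expE\frac1{X+u}=\frac2{r^2}\big(u-\sqrt{u^2-r^2}\big),\qquad
\Phi(u)=\Big(u+\frac{ir}2\Big)^2m(u)-\Big(u+\frac{ir}2\Big).
\]
The function $m$ is bounded, equals $1/u+O(|u|^{-3})$ at infinity, and continues analytically to $u=0$ with value $-2i/r$. So $\Phi$ is bounded and vanishes at $0$, and
\be\label{Phi}
|\Phi(u)|\le C\min(1,|u|).
\ee

Fix $\xi$. For $\im z\ge0$ consider the configuration (\ref{config}) with $t$ replaced by $z$, and with $A_x=b_x+ir/2+i\eta_x$. Let $Y(z)$ and $\Sigma(z)$ be the corresponding values of $F_x$ and of the number $\Sigma$ in Lemma \ref{lem:rank}. Put $u(z)=\Sigma(z)+b_x+i\eta_x\in\Hm$. These functions are holomorphic near the closed upper half-plane. Integrating the formula (\ref{rank}) for $g$ over $X$ gives
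\be\label{diff}
\nres(g)-\nabs(g)=Z^{-1}\,\expE_\xi\int_{|t|\le T\epsilon}Y(t)^2\,\Phi(u(t))\,\gamma(t)\,dt,
\ee
where $Z=\int_{|t|\le T\epsilon}\gamma\,dt\in[1/2,1]$. On the real line the exterior network may resonate with the block, and $u$ need not be small. We therefore move the contour.

By (\ref{remez2}) with $\theta=\eta/2$, we have $|Y(z)|^2\le e^{6\Lambda}(1+|z|)^{4n}\Theta$. Since $n\epsilon\le1$, it follows that
\be\label{gauss}
|Y^2\gamma|(t+is)\le C\epsilon^{-1}e^{6\Lambda}e^{-t^2/(2\epsilon^2)}\,\Theta,\qquad t\in\Rm,\quad 0\le s\le\epsilon .
\ee
The integral of the right side over $|t|>T\epsilon$ is at most $Ce^{-2\Lambda}\Theta\le C\epsilon\Theta$. Let
\[
I(s)=\expE_\xi\int_\Rm|Y^2\gamma|(t+is)\,dt .
\]
Then $I(0)\le C\Theta$ and $I(\epsilon)\le Ce^{6\Lambda}\Theta$. For each $\xi$, the function $Y\gamma^{1/2}$ is holomorphic in the strip and has Gaussian decay. By Plancherel's theorem its squared $L^2$ norm on the line $\im z=s$ is the Laplace transform, in $s$, of a positive measure. Hence $I$ is log-convex, and
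\be\label{Is}
I(s_0)\le I(0)^{1-1/\Lambda}I(\epsilon)^{1/\Lambda}\le C\Theta,\qquad s_0=\epsilon/\Lambda .
\ee

Now let $z=t+is_0$ with $|t|\le T\epsilon$, and put $S=|\Sigma(z)+b_x|$. On $B'=B\setminus\{x\}$ we have $|A_y-b_y|\le CT\epsilon$ and $\im A_y\ge s_0$. Take $v=\psi$ in (\ref{chi}). Since $\psi$ is a gradient, $w\ip f\psi=0$, and so
\[
\Sigma+b_x=\sum_{y\in B'}(A_y-b_y)\chi_y\psi_y+\ip\psi{b\chi}.
\]
By (\ref{res}), $S\le CT\epsilon\,(1+\norm\chi_{B'})$. The inequality in (\ref{chi}) gives $s_0\norm\chi_{B'}^2\le\im\Sigma\le S$. Combining the two,
\[
S\le CT\epsilon+C\,T^2\epsilon^2/s_0\le C\epsilon\Lambda^2 .
\]
Thus $|\Phi(u(z))|\le C\epsilon\Lambda^2$ for these $z$, by (\ref{Phi}).

Finally, extend the integral in (\ref{diff}) to $\Rm$, move it to the line $\im z=s_0$, and discard the part where $|t|>T\epsilon$. By (\ref{Phi}) and (\ref{gauss}), the first and last steps cost at most $C\epsilon\Theta$. What remains is at most $C\epsilon\Lambda^2I(s_0)$, and (\ref{Is}) completes the proof.\qed

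\subsection*{Changing the loss on one edge}

By (\ref{rank}), the effect of a change of loss at $x$ is governed by the mean of $F_x^2$. The next lemma bounds this mean independently of the size of the losses. It is the only place where the variation of $\rho$ enters quantitatively.

\begin{lem}\label{lem:loss}
Let $\hat\nu$ be the law of $(a_y+i\hat\eta_y)_{y\in B}$, with arbitrary $\hat\eta_y\in(0,1]$. In the setting above, and with $P$ as in (\ref{P}),
\be\label{loss1}
|\hat\nu(F_x^2)|\le\Big(\frac C{\epsilon\theta}\Big)^{2n}\Theta+C^n\theta^{1/4}P\qquad\text{for all }\theta\in(0,1).
\ee
If instead $B=E_L$ and $L\ge3$, then $|\hat\nu(F_x^2)|\le C^{|B|}P$ for every edge $x$.
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:loss}:} Let $H$ be holomorphic near the closed upper half-plane. Differentiating $\int H(s+it)\rho(s)\,ds$ in $t$ and integrating by parts gives
\[
\int H(s)\rho(s)\,ds=\int H(s+i)\rho(s)\,ds+i\int_0^1\!\!\int H(s+it)\,\rho'(ds)\,dt=:\int H\,d\tilde\rho .
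\]
The complex measure $\tilde\rho$ is supported in $[a_*,a^*]+i[0,1]$, and by (\ref{BV}) it satisfies $\int(\im z)^{-3/4}\,d|\tilde\rho|\le C$. Applying the identity in each variable,
\[
\hat\nu(F_x^2)=\int F_x\big((z_y+i\hat\eta_y)_{y\in B}\big)^2\,\prod_{y\in B}\tilde\rho(dz_y).
\]
Let $t_1\le t_2\le t_3$ be the three smallest of the numbers $\im z_y$. By (\ref{remez2}), the region $t_1\ge\theta$ contributes at most the first term in (\ref{loss1}). Everywhere, (\ref{t23}) gives
\[
|F_x|^2\le\frac{CP}{t_2t_3}\le CP\,t_1^{1/4}(t_1t_2t_3)^{-3/4}\le CP\,t_1^{1/4}\prod_{y\in B}(\im z_y)^{-3/4}.
\]
Integrating over the region $t_1<\theta$ gives the second term in (\ref{loss1}). For $B=E_L$ we integrate the same bound over all $z$, using $t_1\le1$.\qed

We can now reduce the loss on the whole torus by a factor of two.

\begin{lem}\label{lem:halve}
Suppose that every block $B_\ell(x)$ has an $\epsilon$-resonator and that (\ref{param}) holds. Then
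\[
d_\Hm\big(\sigma_L(\eta),\sigma_L(\eta')\big)\le C\epsilon\Lambda^3\qquad\text{for all }\eta'\in[\eta/2,\eta].
\]
\end{lem}

\noindent{\bf Proof of Lemma \ref{lem:halve}:} Each block $B_\ell(x)$ meets at most $Cn$ others. So $E_L$ can be divided into at most $Cn$ classes, such that the blocks of the edges in one class are disjoint. We lower the loss from $\eta$ to $\eta'$ on one class at a time. At every stage all losses lie in $[\eta/2,\eta]$.

Let $x$ belong to the current class and let $B=B_\ell(x)$. Let $\nu$ and $\nu'$ be the laws of the conductances in $B$ before and after the step. They differ only in the loss at $x$. Construct $\nres$ and $\nabs$ with the losses of $\nu$. Under $\nres$ the real parts of the conductances have a density bounded by $(C/\epsilon)^n$, supported in $\prod_y[b_y-r,b_y+r]$. On this set their density under $\nu$ is at least $c_0^n$. Hence $\alpha\nres\le\nu/2$ with $\alpha=(c\epsilon)^n$, and
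\[
\tilde\nu=\nu-\alpha\nres+\alpha\nabs\ \ge\ \tfrac12\nu+\alpha\nabs
\]
is a probability measure. It does not depend on the conductances outside $B$.

By (\ref{compare}), both $\nu(W_B)$ and $\nu'(W_B)$ are at least $c\eta P$. Under $\nabs$ the loss at $x$ is at least $r/2$. Using (\ref{compare}) again for the upper bound, we find
\be\label{W}
c\,(\eta P+\alpha\Theta)\le\tilde\nu(W_B)\le C\eta^{-2}P .
\ee
Lemma \ref{lem:swap} now gives
\[
|\tilde\nu(g)-\nu(g)|\le C\epsilon\Lambda^2\alpha\Theta\le C\epsilon\Lambda^2\,\tilde\nu(W_B).
\]
Next, use (\ref{rank}) and (\ref{loss1}), with $\theta$ chosen so that $C^n\theta^{1/4}=\epsilon$. The logarithm of $(C/\epsilon\theta)^{2n}/(\epsilon\alpha)$ is at most $Cn(n+\log(1/\epsilon))$, which is less than $\log(1/\eta)$ by (\ref{param}). Therefore
\[
|\nu(g)-\nu'(g)|\le\eta\Big(\frac C{\epsilon\theta}\Big)^{2n}\Theta+\epsilon\eta P\le\epsilon\,(\alpha\Theta+\eta P)\le C\epsilon\,\tilde\nu(W_B).
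\]

We have shown that (\ref{local}) holds for both pairs $(\nu,\tilde\nu)$ and $(\nu',\tilde\nu)$, with $\delta=C\epsilon\Lambda^2$ and $M=C\eta^{-3}$. By two applications of Lemma \ref{lem:interp}, the step moves $\sigma$ by at most $C\epsilon\Lambda^2\log(1/\eta)$. Summing over the classes gives the result.\qed

\subsection*{Proof of Theorem \ref{theo:key}.}

Let $A=a+i\eta$ with $\eta\le1$. In (\ref{Gam}) we have $\norm v\ge1$. The choices $v'=\bar v$ and $v'=f$ give $\im\Gamma=\eta\norm v^2$ and $|\Gamma|\le C\norm v$. Hence
\be\label{crude}
\im\Gamma\ge\eta,\qquad|\Gamma|\le C/\eta .
\ee
So for fixed $\eta$, $\Gamma$ lies in a fixed closed disc contained in $\Hm$. The image of this disc under $z\mapsto1/(z+w)$ is again a disc, hence convex. It follows that $\sigma_L(\eta)$ lies in the original disc.

Now take
\[
\ell=\big\lfloor c_2|\log\eta|^{1/(2d)}\big\rfloor,\qquad\epsilon=e^{-c_1\ell},
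\]
with $c_2\le1/4$. We have $n\le C\ell^d$. If $c_2$ and then $\eta_0$ are chosen small enough, Lemma \ref{lem:res} applies and (\ref{param}) holds for all $\eta\le\eta_0$. The blocks fit in the torus as long as $\eta\ge\eta_L:=\exp(-L^{2d})$, and we take $L_0$ so large that $\eta_L\le\eta_0$. For these $\eta$ the bound in Lemma \ref{lem:halve} is at most $C\omega(\eta)$. Summing over dyadic scales, and decreasing the constant $c$ in (\ref{omega}), gives
\[
d_\Hm\big(\sigma_L(\eta),\sigma_L(\eta')\big)\le C\omega(\eta),\qquad\eta_L\le\eta'\le\eta\le\eta_0 .
\]
Since $\sigma_L(\eta_0)$ lies in a fixed disc, all these values lie in a fixed compact subset of $\Hm$. On that set the hyperbolic and Euclidean distances are comparable. This proves the theorem for $\eta'\ge\eta_L$.

For smaller losses use Lemma \ref{lem:loss} with $B=E_L$. In this case $F(A^B)=f/(i+w)$, so
\[
\Big|\frac d{d\eta}\expE g\Big|\le\sum_x|\expE F_x^2|\le C^{L^d}|i+w|^{-2}.
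\]
At $\eta=\eta_L$ we have $|\expE g|=|\sigma_L(\eta_L)+w|^{-1}\ge c|i+w|^{-1}$. Since $|i+w|\ge1$ and $C^{L^d}\eta_L\to0$, this lower bound persists on $(0,\eta_L]$, with a smaller constant, once $L_0$ is large. Hence $|\frac d{d\eta}\sigma_L|\le C^{L^d}$ there, and
\[
|\sigma_L(\eta)-\sigma_L(\eta')|\le C^{L^d}\eta\le\sqrt\eta,\qquad0<\eta'\le\eta\le\eta_L .
\]
A slight enlargement of the compact set finishes the proof.

If $0$ is admissible, take instead $\ell=2$ and $\epsilon=\eta^{c_3}$ with $c_3$ small. Then (\ref{param}) holds for all small $\eta$, the blocks always fit, and the dyadic sum gives $\omega(\eta)=\eta^c$.\qed

\subsection*{Proof of Theorem \ref{theo:main}.}

Let $V$ be spanned by the gradients and $e_1$, let $f=L^{-d/2}e_1$, and let $w\in\Hm$. For $\eta\le\eta_0$ write $\Gamma=\Gamma_L(a+i\eta)$ and $\sigma=\sigma_L(\eta)$. The definition of $\sigma$ gives
\[
\sigma-\bar\Gamma(i\eta)=\expE\Big[\frac{\sigma+w}{\Gamma+w}\,\big(\Gamma-\bar\Gamma(i\eta)\big)\Big].
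\]
By (\ref{crude}) and Theorem \ref{theo:key}, the fraction has modulus at most $1+|\sigma-\Gamma|/\eta\le C\eta^{-2}$. Thus, uniformly in $w$,
\be\label{fixedeta}
|\sigma_L(\eta)-\bar\Gamma(i\eta)|\le C\eta^{-2}\,\expE\,|\Gamma_L(a+i\eta)-\bar\Gamma(i\eta)| ,
\ee
and the right side tends to zero as $L\to\infty$ by (\ref{hom}). Letting $L\to\infty$ in Theorem \ref{theo:key} yields
\be\label{bar}
\bar\Gamma(i\eta)\in K,\qquad|\bar\Gamma(i\eta)-\bar\Gamma(i\eta')|\le C\omega(\eta),\qquad0<\eta'\le\eta\le\eta_0 .
\ee
So $\bar\Gamma$ exists and belongs to $K$.

Now fix $L\ge L_0$. As $\eta'\downarrow0$, $\Gamma_L(a+i\eta')$ converges to $\Gamma_L$ almost surely, while $|g|\le1/\im w$. By dominated convergence and Theorem \ref{theo:key},
\[
\expE\frac1{\Gamma_L+w}=\frac1{\sigma(w)+w},\qquad\text{where }\ \sigma(w)=\lim_{\eta'\downarrow0}\sigma_L(\eta')\in K .
\]
Let $\Delta$ denote the right side of (\ref{mainbound}). Theorem \ref{theo:key}, (\ref{fixedeta}) and (\ref{bar}) show that $|\sigma(w)-\bar\Gamma|\le C\Delta$ for all $w\in\Hm$. Since both numbers lie in $K$, we conclude that
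\[
\Big|\,\frac{\im\expE(\Gamma_L+w)^{-1}}{\im(\bar\Gamma+w)^{-1}}-1\Big|\le C\Delta\qquad\text{for all }w\in\Hm .
\]
For $w=-t+is$, this fraction is the ratio of the Poisson integrals, at the point $t+is$, of the law of $\Gamma_L$ and of $p$. Letting $s\downarrow0$, we see that the law of $\Gamma_L$ lies between the measures $(1\pm C\Delta)\,p(t)\,dt$. This proves (\ref{mainbound}), after enlarging its constant. The last assertion follows by letting $L\to\infty$ and then $\eta\downarrow0$.\qed

\subsection*{Proof of Theorem \ref{theo:lap}.}

Let $t_0\in(-a^*,-a_*)$. Then $a+t_0$ changes sign, so its density satisfies (\ref{lower}) for some $c_0,r,b_\pm$. For $|t-t_0|\le r$, the density of $a+t$ satisfies (\ref{lower}) with the same $c_0$ and $b_\pm$, and with $r/2$ in place of $r$. Hence (\ref{bar}) holds for $\bar\Gamma(t+i\eta)$, with constants and a set $K$ independent of such $t$. The functions $t\mapsto\bar\Gamma(t+i\eta)$ therefore converge uniformly near $t_0$ as $\eta\downarrow0$, and the limit takes values in $K$. The statement about $\mu$ follows from (\ref{hom}) and the Stieltjes inversion formula.\qed

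\subsection*{Proof of Corollary \ref{cor}.}

(i) The left side is symmetric and bilinear in $(h,h')$, as is the right side, so we may assume that $h'=h$. If $\Pi h_L=0$ the left side vanishes. Otherwise let $V$ be the space of gradients, $f=\Pi h_L/\norm{\Pi h_L}$ and $w=0$. Then
\[
L^{-d}\,\expE\ip{h_L}{\nabla u_{L,\eta}}=\frac{L^{-d}\norm{\Pi h_L}^2}{\sigma_L(\eta)} .
\]
The numerator converges to the squared $L^2$ norm $q$ of the gradient part of $h$, and $\int h\cdot\nabla\bar u=q/\bar\Gamma$. If $i\eta$ is replaced by a real number $z>-a_*$, the left side converges to $q/\bar\Gamma(z)$ by the homogenization theorem for uniformly elliptic networks \cite{Kun,GNO}. Vitali's theorem extends this to $z=i\eta$, for each fixed $\eta>0$. Theorem \ref{theo:key} and (\ref{bar}) then allow $\eta$ to tend to zero in any manner.

(ii) Let $\mathbf\Gamma_L$ be the $2\times2$ effective conductivity matrix of the torus. Take for $V$ the space of all curl-free fields, and let $f=L^{-1}e_2$. By (\ref{Gam}), the corresponding $\Gamma$ is $\Gamma'_L=1/(\mathbf\Gamma_L^{-1})_{22}$. For $A=a+i\eta$ it converges in probability to $\bar\Gamma(i\eta)$, and it is bounded by (\ref{crude}). The proof of Theorem \ref{theo:main} therefore applies, and for the lossless network $\Gamma_L'$ has the same Cauchy limit as $\Gamma_L$.

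Rotation by a right angle exchanges curl-free fields on the torus with divergence-free fields on the dual torus. Consequently the dual network with conductances $-1/a_x$ has net flux $-(\mathbf\Gamma_L^{-1})_{22}=-1/\Gamma_L'$. By assumption this flux has the law of $\Gamma_L$. If $X$ is Cauchy with parameter $\bar\Gamma$, then $-1/X$ is Cauchy with parameter $-1/\bar\Gamma$. Hence $\bar\Gamma=-1/\bar\Gamma$, and so $\bar\Gamma=i$.\qed

\section{Construction of the resonators}\label{sec:res}

We obtain a localized mode by separation of variables, using positive conductances in one direction and negative conductances in the others.

\subsection*{One dimension}

\begin{lem}\label{lem:1d}
Let $0<r<\beta$ and $0<\lambda<2\beta$. There are real sequences $\kappa_m\in[\beta-r,\beta+r]$ and $u_m$, $m\in\Zm$, such that $u_0=1$, $u_1\ne u_0$, $u_m$ decays exponentially as $|m|\to\infty$, and
\be\label{1d}
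\kappa_{m-1}(u_m-u_{m-1})-\kappa_m(u_{m+1}-u_m)=\lambda u_m .
\ee
\end{lem}

\noindent{\bf Proof:} Write $1/\kappa_m=1/\beta+s_m$, $j_m=\kappa_m(u_{m+1}-u_m)$ and $X_m=(u_m,j_m)$. Then (\ref{1d}) reads $X_{m+1}=\mathsf T\,\mathsf S_{s_m}X_m$, where
\[
\mathsf S_s(u,j)=(u+sj,\ j),\qquad\mathsf T(u,j)=\big(u+j/\beta,\ j-\lambda(u+j/\beta)\big).
\]
The map $\mathsf T$ preserves the positive definite form $Q(u,j)=\lambda u^2+(\lambda uj+j^2)/\beta$. Its determinant is $1$ and its trace is $2-\lambda/\beta\in(0,2)$. In coordinates orthonormal for $Q$, it is therefore a rotation through an angle of size strictly between $0$ and $\pi/2$. Moreover,
\[
Q(\mathsf S_sX)=Q(X)+s\,q(X)+s^2\lambda j^2,\qquad q(u,j)=\lambda j\,(2u+j/\beta).
\]
The form $q$ vanishes only on two lines, whereas $X$, $\mathsf TX$ and $\mathsf T^2X$ span three different lines when $X\ne0$. By compactness there is $c>0$ such that $\max_{0\le m\le2}|q(\mathsf T^mX)|\ge cQ(X)$ for all $X$.

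Fix a small $s>0$ and start from $X_0=(1,1)$. In each group of three consecutive steps, choose $s_m=\pm s$ at a step where this maximum is attained, with sign opposite to that of $q$. Choose $s_m=0$ at the other two steps. Each group multiplies $Q$ by at most $1-cs+Cs^2<1$. For $m<0$ we argue in the same way with $X_m=\mathsf S_{-s_m}\mathsf T^{-1}X_{m+1}$. Finally, $u_1-u_0=1/\kappa_0\ne0$.\qed

\subsection*{$d\ge2$: Proof of Lemma \ref{lem:res}}

By translation we may assume that $x=(0,e_j)$ for some $j$. If $0$ is admissible, take $b=0$ and let $\psi$ be minus the gradient of the indicator of the origin. Then (\ref{res}) holds for every $\epsilon>0$.

In general, fix $\lambda>0$ with $(d-1)\lambda<2b_+$ and $\lambda<2|b_-|$. Apply Lemma \ref{lem:1d} with parameters $(b_+,(d-1)\lambda)$ to obtain $(\kappa^+,u^+)$, and with parameters $(|b_-|,\lambda)$ to obtain $(\kappa^-,u^-)$. On $\Zm^d$ define
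\[
b(k,k+e_1)=\kappa^+_{k_1},\qquad b(k,k+e_l)=-\kappa^-_{k_l}\ \ (l\ge2),\qquad U(k)=u^+_{k_1}\prod_{l=2}^du^-_{k_l}.
\]
All these conductances are admissible, by (\ref{lower}). The function $U$ decays exponentially, $\nabla U(x)\ne0$, and
\[
\nabla^*(b\nabla U)=(d-1)\lambda U-(d-1)\lambda U=0 .
\]
Let $U_\ell$ equal $U$ on $\{|k|_\infty\le\ell-1\}$ and zero elsewhere, and put $\psi=\nabla U_\ell/\nabla U(x)$. Then $\psi$ vanishes outside $B=B_\ell(x)$, $\psi_x=1$, and $\norm\psi\le C$. The function $\nabla^*(b\psi)$ is supported where $\ell-1\le|k|_\infty\le\ell$, and it is bounded by $Ce^{-c\ell}$.

On the cube $[-\ell,\ell]^d$, a curl-free field $v$ is the gradient of a function $v^0$ with $v^0(0)=0$ and $|v^0|\le d\ell\norm v_B$. Summation by parts gives
\[
|\ip\psi{bv}|=\Big|\sum_kv^0(k)\,\nabla^*(b\psi)(k)\Big|\le C\ell^{d+1}e^{-c\ell}\norm v_B .
\]
For large $\ell$ this is (\ref{res}) with $\epsilon=e^{-c\ell/2}$.\qed

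\end{document}
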